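\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\TC}{\mathrm{TC}}
\newcommand{\cat}{\mathrm{cat}}
\newcommand{\type}{\mathrm{type}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Motion planning for unlabelled points]{Topological complexity of motion planning for unlabelled points on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Topological complexity, configuration spaces, braid groups, Borel constructions.}
\subjclass[2020]{55M30, 55R80, 20F36.}

\begin{document}

\begin{abstract}
We determine Farber's topological complexity (TC), and all its sequential versions, for the space of $n\geq2$ unordered points on any aspherical surface of finite type. For the plane, that is, for Artin's braid group, TC equals $2n-3$, as conjectured by Bianchi and Recio-Mitter. It equals $2n$ for the torus and the M\"obius band, and $2n+2$ for all other closed aspherical surfaces. The upper bounds that improve on dimension come from writing the configuration space as a Borel construction and planning motions along the orbits of a torus. The lower bounds use Borromean braids for the plane, a fibration argument for closed hyperbolic surfaces, and mod 2 cup products for the M\"obius band and the Klein bottle.
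\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notation}\label{intro}

Farber and Yuzvinsky~\cite{FY} proved that the topological complexity of the space of $n\geq2$ distinct labelled points in the plane is
\begin{equation}\label{ordered}
\TC(F(\R^2,n))=2n-3.
\end{equation}
Cohen and Farber~\cite{CF} solved the same problem on closed orientable surfaces. When the moving points are interchangeable, the relevant space is the unordered configuration space $C(S,n)=F(S,n)/\Sigma_n$ of the surface $S$. Much less is known about it, because the cohomology classes used in the labelled case do not descend to the quotient. Building on~\cite{GLO,GR}, Bianchi and Recio-Mitter~\cite{BR} computed $\TC(C(S,n))$ for the annulus and for punctured surfaces of negative Euler characteristic. For closed aspherical surfaces they narrowed it down to three possible values. For the plane their lower and upper bounds grow like $3n/2$ and $2n$, and they conjectured that~(\ref{ordered}) remains true without labels. We prove this conjecture and settle all the remaining aspherical surfaces of finite type.

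\begin{theorem}\label{main}
Let $S$ be a closed connected surface with a finite, possibly empty, set of points removed, other than $S^2$ and $\R\mathrm{P}^2$. For $n\geq2$ and $r\geq2$ the sequential topological complexity of $C(S,n)$ is as follows.
$$
\begin{array}{l|c|c}
S&\TC_r(C(S,n))&\TC(C(S,n))\\ \hline
\text{plane}&r(n-1)-1&2n-3\\
\text{annulus}&rn-1&2n-1\\
\text{any other non-compact surface}&rn&2n\\
\text{torus}&r(n+1)-2&2n\\
\text{any other closed surface}&r(n+1)&2n+2
\end{array}
$$
\end{theorem}

For $r=2$, the annulus and the non-compact surfaces with $\chi<0$ are the cases computed in~\cite{BR}; we include short proofs valid for all $r$. To the best of our knowledge the results for the plane (beyond small $n$), the M\"obius band and the closed surfaces are new, already for $r=2$. We make no claim about $S^2$ or $\R\mathrm{P}^2$.

Our starting point is the work of Gonz\'alez, Grant, Torres-Giese and Xicot\'encatl on projective product spaces~\cite{GGTX}. They regard these spaces as Borel constructions, so that equivariant motion planning~\cite{CG} applies. Following~\cite{Gr,OW}, they also bound $\TC(X)$ by the dimension of the target of a map out of $X\times X$ on whose fibers the two projections are homotopic. Section~\ref{borel} combines the two ideas. For the plane, the annulus and the torus, $C(S,n)$ is a Borel construction with a torus acting on it, and the map we use is the quotient by the diagonal action. Its fibers have the required property because the fixed point sets are connected. Sections~\ref{tori}--\ref{klein} give the matching lower bounds.

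\medskip
We now fix notation. All invariants are reduced. Thus $\TC_r(X)$ is the least $k$ such that $X^r$ is covered by $k+1$ open sets on each of which the $r$ projections to $X$ are homotopic, and $\TC=\TC_2$; see~\cite{Fa,Ru}.

For $S$ as in Theorem~\ref{main}, the Fadell--Neuwirth fibrations~\cite{FN} show that $F(S,n)$ and $C(S,n)$ are aspherical manifolds. They also show that $\pi_1F(S,n)$ has cohomological dimension at most $h$, where $h=n-1$ for the plane, $h=n$ for other non-compact surfaces, and $h=n+1$ for closed ones. By Serre's theorem the same bound holds for the torsion-free group $\pi_1C(S,n)$. The category of an aspherical space is the cohomological dimension of its fundamental group~\cite{EG}, so
\begin{equation}\label{dimension}
\TC_r(C(S,n))\leq\cat(C(S,n)^r)\leq rh.
\end{equation}

A loop in $C(S,n)$ is \emph{pure} if it lifts to a loop in $F(S,n)$, whose coordinates are then its \emph{strands}. A free homotopy between pure loops lifts to $F(S,n)$, and so matches their strands by free homotopies. The \emph{linking number} of two strands in $\C$ is the winding number of their difference.

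We write $\T^k=(S^1)^k\subset\C^k$, and identify $\lambda\in\Z^k$ with the loop $t\mapsto(e^{2\pi i\lambda_jt})_j$ in $\T^k$. The letter $\varepsilon$ denotes a sufficiently small positive number. The \emph{planetary torus} is
$$
c\colon\T^{n-1}\to F(\C,n),\qquad c(z)=(iz_1,-iz_1,2z_2,\ldots,(n-1)z_{n-1}).
$$
In the loop $c\lambda$, strand $j+1$ has linking number $\lambda_j$ with every earlier strand. Consequently, if the planetary torus is placed in a small disc of $S$, then
\begin{equation}\label{planets}
\text{$c\lambda$ is null-homotopic in $C(S,n)$ only if $\lambda=0$.}
\end{equation}
Indeed, a null-homotopy lifts to $F(S,n)$, and then to the ordered configuration space of the universal cover of $S$, which is a plane.

\section{Borel constructions}\label{borel}

For free actions and $r=2$, a bound of the following kind appears in~\cite{Gr}. Our actions are not free, and the isotropy is handled by the connectivity condition familiar from~\cite{CG}.

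\begin{proposition}\label{orbits}
Let $T$ be a $k$-dimensional torus, $H<T$ a finite subgroup, and $Y$ a finite simplicial $H$-complex of dimension $m$. Put $X=T\times_HY$. If the fixed set $X^L$ is empty or path-connected for every subgroup $L\leq H$, then
$$\TC_r(X)\leq r(m+k)-k.$$
\end{proposition}

\begin{proof}
Let $q\colon X^r\to B$ be the quotient by the diagonal action of $T$. Then $B=((T^r/T)\times Y^r)/H^r$ is a compact polyhedron of dimension $d=r(m+k)-k$.

The fiber of $q$ through $(x_1,\ldots,x_r)$ is an orbit $T/L$, where $L\leq H$ fixes every $x_j$. Choose a path $\gamma_j$ from $x_1$ to $x_j$ in $X^L$. Then $(tL,s)\mapsto t\gamma_j(s)$ is a homotopy, on this fiber, from the first projection to the $j$-th one. As $X$ is an ANR, the projections are also homotopic on a neighborhood of the fiber. As $q$ is closed, this neighborhood contains $q^{-1}(V)$ for some open neighborhood $V$ of the image point.

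We conclude as in~\cite[Theorem~4.3]{Gr} and~\cite[Theorem~3.3]{GGTX}. Triangulate $B$ so finely that the star of each vertex of the barycentric subdivision lies in one of the sets $V$. For $0\leq i\leq d$, let $V_i$ be the union of the open stars of the barycenters of the $i$-simplices. This union is disjoint, so the projections are homotopic on $q^{-1}(V_i)$. These $d+1$ open sets cover $X^r$.
\end{proof}

To apply this we need the standard equivariant form of the Andreotti--Frankel theorem~\cite{AF}.

\begin{lemma}\label{affine}
A smooth complex affine variety $Y$ of dimension $m$, with an algebraic action of a finite group $H$, is $H$-homotopy equivalent to a finite simplicial $H$-complex of dimension at most $m$.
\end{lemma}

\begin{proof}
Embed $Y$ equivariantly as a closed subvariety of a unitary representation. The function $|y|^2$ is invariant, proper and strictly plurisubharmonic. Being real algebraic, it has finitely many critical values, so $Y$ deformation retracts equivariantly onto a compact sublevel set. There we approximate $|y|^2$ by an invariant Morse function~\cite{Wa}. A $C^2$-close approximation is still strictly plurisubharmonic, so its indices are at most $m$. By equivariant Morse theory~\cite{Wa}, $Y$ is obtained up to $H$-homotopy by attaching finitely many sets $H\times_LD(V)$, where $D(V)$ is the disc of an $L$-representation of real dimension at most $m$. Equivariant triangulation and simplicial approximation finish the proof.
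\end{proof}

\begin{theorem}\label{upper}
For $n\geq2$, the number $\TC_r(C(S,n))$ is at most $r(n-1)-1$ for the plane, at most $rn-1$ for the annulus, and at most $r(n+1)-2$ for the torus.
\end{theorem}

\begin{proof}
In each case we show that $C(S,n)$ is $T$-homotopy equivalent to $T\times_HY$ with $Y$ smooth and affine, and we check the fixed sets. Lemma~\ref{affine} and Proposition~\ref{orbits} then apply. Let $\mu_l\subset S^1$ be the group of $l$-th roots of unity.

\emph{The plane.} Let $T=S^1$ act on $\C$ by rotations. The space $C(\C,n)$ deformation retracts equivariantly onto the configurations with sum zero. These correspond to the polynomials $z^n+a_2z^{n-2}+\cdots+a_n$ with non-zero discriminant $\delta$. Under scaling of the roots, $\delta$ is homogeneous of degree $n(n-1)$. Hence $Y=\delta^{-1}(1)$ is smooth and affine of dimension $n-2$, and the configurations with sum zero form the space $\C^*\times_HY\simeq S^1\times_HY$, where $H=\mu_{n(n-1)}$.

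Let $l\geq2$. A $\mu_l$-invariant configuration consists of free orbits and, possibly, the origin. It avoids the origin if $l\mid n$ and contains it if $l\mid n-1$. These two cases exclude each other. So the fixed set of $\mu_l$ is empty or is the connected space $C(\C^*/\mu_l,\lfloor n/l\rfloor)$.

\emph{The annulus.} Take $S=\C^*$ and $T=S^1$. The configurations with product $1$ form a smooth affine variety $Y$ of dimension $n-1$, and $C(\C^*,n)=\C^*\times_{\mu_n}Y$. For $l\mid n$, the fixed set of $\mu_l$ is the connected space $C(\C^*/\mu_l,n/l)$.

\emph{The torus.} Let $S=T$ be an elliptic curve, acting on itself by translations. Let $H$ be its $n$-torsion subgroup and $Y$ the space of configurations with sum zero. Then $C(T,n)=T\times_HY$. By Abel's theorem and Riemann--Roch, the effective divisors of degree $n$ with sum zero form a projective space of dimension $n-1$. The non-reduced ones form a non-empty hypersurface, so its complement $Y$ is smooth and affine. The fixed set of $L\leq H$ is empty or is the connected space $C(T/L,n/|L|)$.
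\end{proof}

\begin{remark}\label{disconnected}
The circle also acts on the M\"obius band and on the Klein bottle. There $\mu_2$ fixes the one-sided orbits pointwise. For $n\geq2$, the number of points on such orbits separates the fixed set of $\mu_2$ in $C(S,n)$ into several components. Section~\ref{klein} shows that in these two cases~$(\ref{dimension})$ cannot be improved.
\end{remark}

\section{Tori in configuration spaces}\label{tori}

\subsection{Weights}
Let $W$ be a connected manifold and $f=(f_1,\ldots,f_r)\colon W\to X^r$ a map. Call an open set $U\subseteq W$ \emph{small} if the restrictions $f_j|_U$ are all homotopic. Call an element of $\pi_1W$ \emph{balanced} if its $r$ images in $X$ are freely homotopic. A cohomology class of $W$, possibly with local coefficients, has \emph{weight at least $w$} if it vanishes on every union of $w$ small open sets. This is a version of the weights in~\cite{FG}. Part~(c) below is a special case of the bounds in~\cite{GLO,FO}.

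\begin{lemma}\label{weights}\
\begin{enumerate}
\item[(a)] If $u_i$ has weight at least $w_i$ and $u_1\cdots u_k\neq0$, then $\TC_r(X)\geq\sum w_i$.
\item[(b)] A class in $H^1(W;R)=\mathrm{Hom}(\pi_1W,R)$ that vanishes on balanced elements has weight at least $1$.
\item[(c)] If $W=\T^k$ and only $0$ is balanced, then $\TC_r(X)\geq k$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\TC_r(X)<\sum w_i$, then $W$ is covered by $\sum w_i$ small open sets. Group them into open sets $U_i$ with $u_i|_{U_i}=0$. The product of lifts of the $u_i$ to the pairs $(W,U_i)$ lies in $H^*(W,W)=0$, which proves~(a). Part~(b) holds because every loop in a small set is balanced. For~(c), apply (a) and (b) to a basis of $H^1(\T^k;\Z)$.
\end{proof}

In all our applications $W$ is a product $W_1\times\cdots\times W_r$, and $f$ is a product of maps $W_j\to C(S,n)$.

\subsection{The plane}
We look for two tori of dimension $n-1$ in $C(\C,n)$ that share only the full twist. Linking numbers alone are too coarse to separate such tori, so we also use triples of strands.

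For a loop $\gamma$ in $F(\C,n)$ and $j=2,3$, call a set of $j$ strands \emph{essential} if it forms a loop that is not null-homotopic in $F(\C,j)$. A pair is essential exactly when its linking number is non-zero. Let $s_j(\gamma)$ be the number of strands that belong to some essential set of $j$ strands, and put
$$
\type(\gamma)=\begin{cases}s_2(\gamma),&\text{if }s_2(\gamma)>0;\\ s_3(\gamma),&\text{otherwise}.\end{cases}
$$
The type is unchanged by free homotopy, relabelling and reflection. It is also unchanged by adding constant strands outside a disc that contains $\gamma$. Indeed, this creates no essential pair, and if $s_2(\gamma)=0$ it creates no essential triple.

Let $g_0,g_1$ be the positively oriented circles through $1/2$ with centers $0$ and $1$. They freely generate $\pi_1(\C-\{0,1\},1/2)$. Define $\beta\colon S^1\to\C-\{0,1\}$ by letting the upper semicircle traverse $g_0g_1g_0^{-1}g_1^{-1}$, and by requiring $\beta(\bar t)=\overline{\beta(t)}$. Then $\beta$ represents the non-trivial element
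$$
g_0g_1g_0^{-1}g_1^{-2}g_0^{-1}g_1g_0,
$$
and its winding numbers around $0$ and $1$ vanish. The group $\pi_1(\C-\{0,1\})$ injects into $\pi_1F(\C,3)$. So for $a\neq0$ the braid $(0,1,\beta^a)$ is Borromean: it is essential, while none of its pairs is. (The symmetry of $\beta$ is needed only in Section~\ref{klein}.)

Define maps $\Phi_n,\Psi_n\colon\T^{n-1}\to F(\C,n)$ by $\Phi_1=(0)$, $\Phi_2(z)=(iz,-iz)$, and
\begin{align*}
\Phi_n(u,t,z)&=z\cdot\bigl(\varepsilon\Phi_{n-2}(u),\,1,\,\beta(t)\bigr),&&u\in\T^{n-3},\quad n\geq3,\\
\Psi_n(u,z)&=z\cdot\bigl(\varepsilon\Phi_{n-1}(u),\,1\bigr),&&u\in\T^{n-2},\quad n\geq2.
\end{align*}
If $e$ denotes the last coordinate of $\lambda\in\Z^{n-1}$, then
\begin{equation}\label{last}
\begin{gathered}
\text{in both $\Phi_n\lambda$ and $\Psi_n\lambda$, the last strand has}\\
\text{linking number $e$ with every other strand.}
\end{gathered}
\end{equation}

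\begin{lemma}\label{parity}
If $0\neq\lambda\in\Z^{n-1}$, then $\type(\Phi_n\lambda)$ is positive and congruent to $n$ modulo $2$.
\end{lemma}

\begin{proof}
We use induction on $n$. The claim is empty for $n=1$. If $e\neq0$, the type is $n$ by~(\ref{last}), and this covers $n=2$.

Let $n\geq3$ and $\lambda=(\nu,a,0)$. No essential pair involves one of the last two strands, so $s_2(\Phi_n\lambda)=s_2(\Phi_{n-2}\nu)$. If this number is positive, induction applies. Suppose that it is zero. If $a\neq0$, each triple $\{j,n-1,n\}$ forms a loop homotopic to $(0,1,\beta^a)$, so the type is $n$. If $a=0$, then $\nu\neq0$, and the last two strands are constant and lie outside a disc containing the others. The type is then that of $\Phi_{n-2}\nu$, and induction applies again.
\end{proof}

\begin{proposition}\label{twotori}
If the loops $\Phi_n\lambda$ and $\Psi_n\lambda'$ are freely homotopic in $C(\C,n)$, then $\lambda=\lambda'=(0,\ldots,0,e)$ for some $e$.
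\end{proposition}

\begin{proof}
Let $e$ and $e'$ be the last coordinates of $\lambda$ and $\lambda'$. By~(\ref{last}), the braid has a strand linking all others $e$ times, and a strand linking all others $e'$ times. Whether or not these strands coincide, we get $e=e'$.

Multiplying the homotopy by the loop of rotations $t\mapsto\exp(-2\pi iet)$, we may assume $e=0$. Then $\lambda'=(\nu,0)$, and $\Psi_n\lambda'$ has the type of $\Phi_{n-1}\nu$. If $\lambda$ or $\nu$ were non-zero, the common type would be positive, so both would be non-zero. Lemma~\ref{parity} would then make the type congruent to both $n$ and $n-1$ modulo $2$.
\end{proof}

\begin{theorem}\label{plane}
$\TC_r(C(\R^2,n))=r(n-1)-1$ for $n\geq2$.
\end{theorem}

\begin{proof}
Take $W=\T^{n-2}\times(\T^{n-1})^{r-1}$. Map the first factor by $u\mapsto\Psi_n(u,1)$, and the others by $\Phi_n$. By Proposition~\ref{twotori}, only $0$ is balanced. Lemma~\ref{weights}(c) gives the lower bound, and Theorem~\ref{upper} gives the upper bound.
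\end{proof}

\subsection{The torus, the annulus, and punctured surfaces}
For a two-sided essential simple closed curve $\alpha$ in $S$, let $\T^k_\alpha$ be the torus of configurations with one point on each of $k$ disjoint parallel copies of $\alpha$. The strands of a loop $\lambda$ in $\T^k_\alpha$ are the powers $\alpha^{\lambda_j}$. Such tori, and the last two cases of the next proof, come from~\cite{BR}.

\begin{proposition}\label{easy}
Theorem~$\ref{main}$ holds for the torus, the annulus, and the non-compact surfaces with $\chi<0$.
\end{proposition}

\begin{proof}
The upper bounds are~(\ref{dimension}) and Theorem~\ref{upper}. For the lower bounds we exhibit tori $W$ of the right dimension in which only $0$ is balanced.

\emph{The torus.} Let $W_1$ be $\T^{n-1}_\alpha$ with one additional stationary point. For $j\geq2$ let $W_j=S\times\T^{n-1}$, mapped by $(y,z)\mapsto y+\varepsilon c(z)$. All strands of a loop in $W_j$, $j\geq2$, have the same homotopy class, while a loop in $W_1$ has a constant strand. So all strands of a balanced element are null-homotopic. Its $W_1$-coordinate and its $S$-coordinates therefore vanish, and the remaining ones vanish by~(\ref{planets}).

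\emph{The annulus.} Let $W_1$ be a planetary torus in a small disc, and let $W_j=\T^n_\alpha$ for $j\geq2$. Again all strands of a balanced element are null-homotopic, and~(\ref{planets}) applies.

\emph{Non-compact surfaces with $\chi<0$.} View $S$ as the interior of a hyperbolic surface with geodesic boundary. Let $\alpha$ be parallel to a boundary component. Let $\alpha'$ be parallel to a second one or, if there is none, let it be a two-sided non-separating geodesic. No non-trivial power of $\alpha$ is freely homotopic to a power of $\alpha'$. Take $W_1=\T^n_\alpha$, and $W_j=\T^n_{\alpha'}$ for $j\geq2$.
\end{proof}

\section{Closed surfaces of negative Euler characteristic}\label{hyperbolic}

In this section $S$ is closed, possibly non-orientable, with $\chi(S)<0$. Put $\pi=\pi_1S$ and $Q=\pi^r$. Tori no longer suffice, and we use instead a manifold fibering over $S^r$. The contribution of the base is given by the next lemma. It is a variant, for arbitrary coefficients, of the computation of the topological complexity of hyperbolic groups in~\cite{Dr,HL}.

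\begin{lemma}\label{base}
Let $V$ be a manifold and $p\colon V\to S^r$ a map. Suppose that $V$ is the union of $2r$ open sets on each of which the $r$ coordinates of $p$ are homotopic. Then $p^*\colon H^{2r}(S^r;M)\to H^{2r}(V;M)$ is zero for every $Q$-module $M$.
\end{lemma}

\begin{proof}
Let $\Delta<Q$ be the diagonal, and let $\widetilde V\to V$ be the $Q$-covering induced by $p$. The components of the preimages of the $2r$ open sets cover $\widetilde V$. Let $Y$ be the nerve of this cover. It is a simplicial $Q$-complex of dimension less than $2r$, in which the stabilizer of a simplex fixes that simplex pointwise. Every stabilizer is conjugate into $\Delta$. An invariant partition of unity gives a $Q$-map $\widetilde V\to Y$, so $p^*$ factors through the Borel cohomology group $H^{2r}_Q(Y;M)$.

Let $Y'$ be the subcomplex of simplices with non-trivial stabilizer. The cells outside $Y'$ are free and have dimension less than $2r$, so $H^{2r}_Q(Y,Y';M)=0$. It therefore suffices to show that $H^{2r}(Q;M)\to H^{2r}_Q(Y';M)$ is zero.

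In $\pi$, the centralizer of a non-trivial element is a maximal cyclic subgroup, and it equals its own normalizer. In particular, non-cyclic subgroups of $\pi$ have trivial centralizer. Let $\mathcal A$ be the set of subgroups $C_1\times\cdots\times C_r$ of $Q$ with each $C_j$ maximal cyclic, on which $Q$ acts by conjugation. For a non-trivial subgroup $L<Q$ conjugate into $\Delta$, we have two cases.
\begin{itemize}
\item If $L$ is cyclic, its centralizer $v(L)$ belongs to $\mathcal A$.
\item If $L$ is not cyclic, it fixes exactly one point $v(L)$ of $Q/\Delta$. Indeed, if $L\leq\Delta$ fixes $(q_1,\ldots,q_r)\Delta$, then each $q_jq_1^{-1}$ centralizes the image of $L$ in $\pi$.
\end{itemize}
Form a graph $Z$ with vertex set $Q/\Delta\sqcup\mathcal A$, joining $\omega\in Q/\Delta$ to $A\in\mathcal A$ when the stabilizer of $\omega$ meets $A$ non-trivially. Suppose $1\neq L\leq L'$. If both groups are cyclic, or both are non-cyclic, then $v(L)=v(L')$. Otherwise $v(L)$ and $v(L')$ are adjacent. So sending the barycenter of a simplex with stabilizer $L$ to $v(L)$ defines a simplicial $Q$-map from the barycentric subdivision of $Y'$ to $Z$.

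The vertex stabilizers of $Z$ are isomorphic to $\pi$ or to $\Z^r$, and its edge stabilizers are cyclic. Since $2r>\max\{2,r\}$, the Mayer--Vietoris sequence gives $H^{2r}_Q(Z;M)=0$. The map in question factors through this group.
\end{proof}

\begin{theorem}\label{closed}
If $S$ is closed and $\chi(S)<0$, then $\TC_r(C(S,n))=r(n+1)$ for $n\geq2$.
\end{theorem}

\begin{proof}
By~(\ref{dimension}) only the lower bound is needed. Let $W_1\to S$ be the bundle of ordered $n$-tuples of distinct tangent vectors of length less than $\varepsilon$ at a common point. The exponential map sends $W_1$ to $F(S,n)$. For $j\geq2$ let $W_j=F(S,n)$, fibered over $S$ by the first point. This gives a map $f\colon W\to C(S,n)^r$ and a fiber bundle $p\colon W\to S^r$. The fiber
$$
N\cong F(\R^2,n)\times F(S-\mathrm{pt},n-1)^{r-1}
$$
has the homotopy type of a finite complex. Put $m=r(n-1)$. We construct a non-zero product $p^*(u)\,v^m$, where $p^*(u)$ has weight at least $2r$ and $v$ has weight at least $1$. Lemma~\ref{weights}(a) then gives the theorem.

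\emph{The class $u$.} Let $U\subseteq W$ be small and connected. Lift a homotopy from $f_j|_U$ to $f_1|_U$ to $F(S,n)$. It shows that $p_j|_U$ is homotopic to one of the $n$ coordinates of $U\to W_1\to F(S,n)$. Each of these coordinates is homotopic to $p_1|_U$, by shrinking the tangent vectors. So the coordinates of $p$ are homotopic on every small set. Let $u$ generate
$$H^{2r}(S^r;\Z Q)\cong H^{2r}_c(\R^{2r})\cong\Z.$$
By Lemma~\ref{base}, $p^*(u)$ has weight at least $2r$.

\emph{The class $v$.} We use the canonical class of Costa and Farber~\cite{CoF}. Let $G=\pi_1C(S,n)$, and let $\Omega$ be the set of cosets of the diagonal in $G^r$. The group $\pi_1W$ acts on $\Omega$ through $f$, and an element has a fixed point exactly when it is balanced. Let $v\in H^1(W;I)$ be the image of $1\in H^0(W;\Z)$ under the connecting map of
$$0\to I\to\Z\Omega\to\Z\to0.$$
The fundamental group of a connected small set fixes a point of $\Omega$, so the sequence splits over that set. Hence $v$ has weight at least $1$.

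\emph{The restriction of $v^m$ to $N$ is non-zero.} Consider the torus $\T^m\subset N$ that is the product of a planetary torus and $r-1$ copies of $\T^{n-1}_\alpha$. Here $\alpha$ is two-sided and essential, and its copies avoid the removed point. The strands of a loop in the planetary torus are null-homotopic in $S$. So a balanced element of $\Lambda=\pi_1\T^m$ vanishes in the last $r-1$ factors, and then in the first by~(\ref{planets}). Thus $\Lambda$ acts freely on $\Omega$, and there is a $\Lambda$-map $\Omega\to\Lambda=\Z^m$. Its additive extension $\Z\Omega\to\Z^m$ restricts to a $\Lambda$-invariant homomorphism $I\to\Z^m$. Up to sign, this takes $v|_{\T^m}$ to the identity class in $H^1(\T^m;\Z^m)$, whose $m$-th power is non-zero. Hence $v^m|_N\neq0$.

\emph{The product is non-zero.} Put $\mathcal H^q=H^q(N;I^{\otimes m})$. Since $N$ is homotopy finite, the Serre spectral sequence of $p$ with coefficients in $\Z Q\otimes I^{\otimes m}$ has
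$$E_2^{s,q}=H^s(S^r;\Z Q\otimes\mathcal H^q).$$
The map $g\otimes x\mapsto g\otimes g^{-1}x$ identifies the diagonal action on $\Z Q\otimes\mathcal H^q$ with the action on the first factor alone. So $E_2^{s,q}=0$ for $s\neq2r$, and $E_2^{2r,q}\cong\mathcal H^q$. In particular the spectral sequence collapses. By multiplicativity, $p^*(u)\,v^m$ is represented in $E_2^{2r,m}$ by the product of $u$ with the $Q$-invariant element $v^m|_N$. Under the identification just made, this product is $v^m|_N\neq0$.
\end{proof}

\section{The Klein bottle and the M\"obius band}\label{klein}

Let $\tau(\zeta)=\bar\zeta+1$ and $\sigma(\zeta)=\zeta+i$. The M\"obius band is $M=\C/\langle\tau\rangle$, and the Klein bottle is $K=\C/\langle\tau,\sigma\rangle$. Let $\mathsf a,\mathsf b\in H^1(K;\Z_2)$ be dual to $\tau,\sigma$. Since $\mathsf a$ is both the orientation character and the reduction of an integral class, we have $\mathsf a^2=0$ and $\mathsf b^2=\mathsf{ab}\neq0$.

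We also use the $n$-dimensional Klein bottle of~\cite{Da},
$$K_n=(\R\times\T^{n-1})\big/\bigl((x,u)\sim(x+1,\bar u)\bigr).$$
Elements of $\pi_1K_n=\Z^{n-1}\rtimes\Z$ are written $(\lambda,m)$. Each coordinate of $\lambda$, reduced mod $2$, defines a class in $H^1(K_n;\Z_2)$. We identify $K_2$ with $K$. The last coordinate of $\T^{n-1}$ makes $K_n$ a $\T^{n-2}$-bundle over $K$. The classes $\mathsf a$ and $\mathsf b$ pull back to $m$ and $\lambda_{n-1}$ mod $2$.

\begin{lemma}\label{cup}
For $1\leq j\leq r$, let $W_j\to K$ be a $\T^q$-bundle and $W_j\to X$ a map. Suppose that $W_j$ carries $q$ classes in $H^1(W_j;\Z_2)$, called vertical, that restrict to a basis on the fiber. Let $\mathsf a_j,\mathsf b_j$ be the pullbacks of $\mathsf a,\mathsf b$ to $W=\prod W_j$ through $W_j$. If the vertical classes, the classes $\mathsf a_j$, and the classes $\mathsf b_1+\mathsf b_j$ all vanish on balanced elements, then $\TC_r(X)\geq r(q+2)$.
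\end{lemma}

\begin{proof}
We have $(\mathsf b_1+\mathsf b_2)^3=\mathsf b_1\mathsf b_2(\mathsf a_1+\mathsf a_2)$. Therefore
$$
\mathsf a_1(\mathsf b_1+\mathsf b_2)^3\prod_{j\geq3}\mathsf a_j(\mathsf b_1+\mathsf b_j)=\prod_{j=1}^r\mathsf a_j\mathsf b_j,
$$
which is the pullback of the top class of $K^r$. By the Leray--Hirsch theorem, its product with the $rq$ vertical classes is non-zero. Now apply Lemma~\ref{weights}(a) and (b).
\end{proof}

The unusual hypothesis is that $\mathsf a_1$ itself vanishes on balanced elements. We achieve it by letting orientation-reversing loops exchange two points in one factor but not in another. This is impossible for $n=1$, so our argument does not recover the equality $\TC(K)=4$ of Cohen and Vandembroucq~\cite{CV}.

\begin{theorem}\label{kleinthm}
$\TC_r(C(K,n))=r(n+1)$ for $n\geq2$.
\end{theorem}

\begin{proof}
Let $W_1=(\C\times\T^{n-1})/\pi_1K$, where $\tau$ acts on $\T^{n-1}$ by conjugation and $\sigma$ acts trivially. The configuration $\overline{c(z)}$ is $c(\bar z)$ with its first two points exchanged. So $(\zeta,z)\mapsto\zeta+\varepsilon c(z)$ defines a map $W_1\to C(K,n)$. Write elements of $\pi_1W_1=\Z^{n-1}\rtimes\pi_1K$ as $(\nu,\gamma)$. The vertical classes are the coordinates of $\nu$ mod $2$.

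For $j\geq2$ let $W_j=K_{n+1}$. Map it to $F(K,n)$ by sending $[x,u]$ to the points $[x+(n-l)/n,\,u_l]$ for $1\leq l\leq n$. These points are distinct because their first coordinates differ mod $1$. The vertical classes are $\lambda_l+\lambda_n$ mod $2$, for $l<n$.

Suppose that $(\nu,\gamma)$ and $(\lambda,m)$ give freely homotopic loops in $C(K,n)$. The second loop is pure, while the first exchanges two points if $\mathsf a(\gamma)\neq0$. Hence $\mathsf a(\gamma)=0$, and $\gamma$ is a translation of $\C$. Every strand of the first loop, and therefore of the second, is freely homotopic to $\gamma$. It follows that $m$ is even and that $\lambda_l\equiv\mathsf b(\gamma)$ mod $2$ for all $l$.

It remains to show that $\nu=0$. The strands of the first loop lift to the paths $t\mapsto t\gamma+\varepsilon c_l(\nu(t))$ in $\C$, where $c_l$ is the $l$-th coordinate of $c$. Each path ends at the $\gamma$-translate of its initial point. This remains true along the lifted free homotopy, so the difference of any two of the paths remains a loop in $\C-\{0\}$. Since $m$ is even, $(\lambda,m)$ is represented by a straight segment, and then all lifts of the strands of the second loop have constant velocity. Lifts with the same displacement $\gamma$ thus have constant difference. So all linking numbers of $c\nu$ vanish, and $\nu=0$.

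Lemma~\ref{cup} with $q=n-1$ gives the lower bound, and~(\ref{dimension}) gives the upper bound.
\end{proof}

\begin{theorem}\label{mobius}
$\TC_r(C(M,n))=rn$ for $n\geq2$.
\end{theorem}

\begin{proof}
By the symmetry of $\beta$, we have $\overline{\Phi_n(u)}=\Phi_n(\bar u)$ for odd $n$. For even $n$ the same holds after exchanging the first two points. For $\Psi_n$ the parities are reversed. So the formulas $x+\varepsilon\Phi_n(u)$ and $x+\varepsilon\Psi_n(u)$ define maps $\varphi,\psi\colon K_n\to C(M,n)$. For odd $m$, exactly one of these two maps sends the loops $(\lambda,m)$ to pure loops.

Suppose that $\varphi(\lambda,m)$ and $\psi(\lambda',m')$ are freely homotopic, and let $e,e'$ be the last coordinates of $\lambda,\lambda'$. We claim that
\begin{equation}\label{claim}
m=m'\text{ is even},\qquad\lambda=(0,\ldots,0,e),\qquad\lambda'=\pm\lambda.
\end{equation}
The two loops trace out cycles of classes $nm$ and $nm'$ in $H_1(M)=\Z$, so $m=m'$. This number is even, since otherwise only one of the loops would be pure.

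Every lift of a strand to $\C$ is now a path from some $\zeta$ to $\zeta+m$. Subtracting $tm$ at time $t$ turns the lifts into disjoint loops. For $\varphi(\lambda,m)$ these loops form \emph{clusters}, one in a small disc around each integer, and each cluster is a copy of $\Phi_n\lambda$ or of its mirror image. The same holds for $\psi(\lambda',m)$, with $\Psi_n\lambda'$. The free homotopy gives a $\tau$-equivariant bijection between the two families of lifts. Under this bijection, corresponding finite subfamilies form freely homotopic braids. Lifts in different clusters have linking number zero.

Assume first that $e\neq0$ or $e'\neq0$. By~(\ref{last}), the clusters of one of the two families are connected through non-zero linking numbers. The bijection therefore takes clusters to clusters. Up to relabelling, the mirror image of $\Psi_n\lambda'$ is $\Psi_n(-\lambda')$. So $\Phi_n\lambda$ is freely homotopic to $\Psi_n(\pm\lambda')$ in $C(\C,n)$, and~(\ref{claim}) follows from Proposition~\ref{twotori}.

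Assume next that $e=e'=0$. Counting the $\tau$-orbits of lifts that belong to an essential pair gives $s_2(\Phi_n\lambda)=s_2(\Psi_n\lambda')$. If this number is zero, no triple meeting more than one cluster is essential, and the same count for triples gives $s_3(\Phi_n\lambda)=s_3(\Psi_n\lambda')$. The two braids thus have the same type. As in the proof of Proposition~\ref{twotori}, Lemma~\ref{parity} forces $\lambda=\lambda'=0$. This proves~(\ref{claim}).

Take $W_j=K_n$ for all $j$, mapped by $\varphi$ for $j=1$ and by $\psi$ for $j\geq2$. As vertical classes take the first $n-2$ coordinates of $\lambda$ mod $2$. By~(\ref{claim}), Lemma~\ref{cup} applies with $q=n-2$ and gives the lower bound. The upper bound is~(\ref{dimension}).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$]
The surfaces under consideration with $\chi\geq0$ are the plane, the annulus, the torus, the Klein bottle and the M\"obius band. They are covered by Theorem~\ref{plane}, Proposition~\ref{easy}, and Theorems~\ref{kleinthm} and~\ref{mobius}. Those with $\chi<0$ are covered by Proposition~\ref{easy} and Theorem~\ref{closed}.
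\end{proof}

\end{document}
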